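# Can Arnold diffusion make the global diffusion coefficient infinite?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Froeschlé map of two coupled standard maps. We prove that there are open sets of parameters, arbitrarily close to the integrable limit, for which an orbit of Arnold diffusion is an elliptic accelerator mode. For almost every such parameter, a set of orbits of positive volume follows this mode forever along a single resonance. The mean square momentum then grows quadratically in time, and the global diffusion coefficient is infinite. The proof uses no numerical input and no perturbation outside the two-parameter family.

---

How the actions of a nearly integrable system spread is a basic question of Hamiltonian dynamics. Orbits can move along a resonance by Arnold's mechanism [1], or across resonances once these overlap [2]. Honjo and Kaneko [3] compared the two mechanisms numerically in the Froeschlé map. They concluded that overlap controls the global diffusion coefficient $D$, which they fitted by a power of the coupling. Later simulations of related systems detected global Arnold diffusion as a very slow process [4].

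Drifting orbits are now known to exist in generic analytic systems [5,6] and, with computer assistance, in explicit maps [7]. Ergodic measures with large support have been found on normally hyperbolic laminations [8]. These results do not determine $D$, which is an average over volume. Near-integrable maps with drifting sets of positive volume were constructed in [9], but the perturbations are designed for the purpose with bump functions and are not analytic. In this letter we find such sets in the Froeschlé map itself.

The map is
$$
\begin{aligned}
p_i(n+1)&=p_i(n)+K\sin q_i(n)+b\sin\big(q_1(n)+q_2(n)\big),\\
q_i(n+1)&=q_i(n)+p_i(n+1),\qquad i=1,2,
\end{aligned}\tag{1}
$$
with $K>0$ and $b\ge0$. As in [3],
$$
D=\lim_{T\to\infty}\frac{\langle |p(T)-p(0)|^2\rangle}{2T},
$$
and we average uniformly over initial points in $[0,2\pi)^4$. For $b=0$ and small $K$, invariant circles confine both momenta, so $D=0$.

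Consider the saddle $q=p=0$ of one standard map on the cylinder. Near a homoclinic point, let $f(X,K)$ be the signed distance between its unstable and stable curves, with $X$ a coordinate along them. We call $K_0$ a *fold parameter* if, at some homoclinic point, $f=f_X=0$, $f_K\ne0$, and $f(\cdot,K_0)$ has a strict local extremum. Any generically unfolding quadratic tangency is an example.

**Theorem.** *Fold parameters accumulate at $K=0$. If $K_0$ is a fold parameter, every neighborhood of $(K_0,0)$ contains a nonempty open set $\mathcal O\subset\{b>0\}$ with the following properties, for some integer $N$.*

1. *For every $(K,b)\in\mathcal O$, the map (1) has an orbit with $p(n+N)=p(n)+(0,2\pi)$ that is periodic modulo $2\pi$ and has four distinct multipliers on the unit circle.*
2. *For almost every $(K,b)\in\mathcal O$, a set of orbits of positive volume satisfies $p(T)=(0,2\pi T/N)+O(1)$. There is $c>0$ such that, for every unit vector $e$ and all large $T$,*
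$$
\big\langle [e\cdot(p(T)-p(0))]^2\big\rangle\ge cT^2 .
$$
*In particular, $D=\infty$.*

*For any $\eta>0$, one can take $\mathcal O\subset(0,\eta)^2$ and have $|p_1|<\eta$ at all times on these orbits.*

Thus the ballistic orbits stay in the resonance $p_1\approx0$, while $p_2$ crosses every invariant circle of the uncoupled map.

We first set up a rule for joining orbits. We then construct an orbit of Arnold diffusion and make it transverse. Next we use the two parameters to cancel its two instabilities, one by a tangency and the other by a change of sign in a transfer matrix. KAM theory then gives positive volume.

Write $z_n=(x_n,y_n)=(q_1(n),q_2(n))$ and $\Delta z_n=z_{n+1}-2z_n+z_{n-1}$. Then (1) becomes
$$
\Delta z_n=\nabla V(z_n),\qquad V=K(2-\cos x-\cos y)+b\,(1-\cos(x+y)).
$$
This is the Euler–Lagrange equation of
$$
\mathcal L(z,z')=\tfrac12|z'-z|^2+\tfrac12\big(V(z)+V(z')\big).
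$$
It is invariant under $z\to-z$, under $x\leftrightarrow y$, and under adding a *rest state* $r_n=2\pi(k+mn)$ with $k,m\in\mathbb Z^2$. The plane of orbits with $x+y=0$ is invariant and carries the standard map for every $b$.

The origin has an expanding multiplier $\lambda$ in the weak direction $e_w=(1,-1)/\sqrt2$, and $\mu=\lambda^\sigma$ in the strong direction $e_s=(1,1)/\sqrt2$. They satisfy
$$
\lambda+\lambda^{-1}=2+K,\qquad \mu+\mu^{-1}=2+K+2b .
$$
We always take $b$ so small that $\sigma<5/4$. In the basis $e_w,e_s$, put $\Lambda=\mathrm{diag}(\lambda,\mu)$ and $C=\Lambda-\Lambda^{-1}$.

For small $Z$, the contraction principle gives a unique small solution $a_j(Z)$, $j\ge0$, with $a_0=Z$. It is $O(\lambda^{-j})$. The nonlinearity is cubic and $\mu<\lambda^3$, so variation of constants gives
$$
a_j=C^{-1/2}\Lambda^{-j}\phi(Z)+O(\lambda^{-3j}),\qquad \phi(Z)=C^{1/2}Z+O(|Z|^3).
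$$
Let $S(Z)$ be the action of this solution. Let $S_n(Z,Z')$ be the action of the unique small solution from $Z$ to $Z'$ in $n$ steps. These functions are analytic, also in $(K,b)$. The following is a version of Shilnikov's lemma [10].

**Lemma 1.** *Locally uniformly in $(K,b)$, and with all derivatives in $Z,Z'$,*
$$
S_n(Z,Z')=S(Z)+S(Z')-\phi(Z)\cdot\Lambda^{-n}\phi(Z')+O(\lambda^{-3n/2}).
$$

*Proof.* Put $a_j=a_j(Z)$ and $a'_j=a_{n-j}(Z')$. Their sum satisfies the equation and the boundary conditions up to $O(\lambda^{-n})$. The linearized Dirichlet problem has a uniformly bounded inverse in the sup norm. Hence the true solution is $z=a+a'+O(\lambda^{-n})$.

Let $k=\lfloor n/2\rfloor$, $v=a_k$ and $v'=a'_k$. Compute the difference between the actions of $z$ and $a$ on $[0,k]$ by the trapezoidal rule, along the segment joining the two sequences. The error is $O(\sum_{j\le k}|z_j-a_j|^3)=O(\lambda^{-3n/2})$.

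Both sequences are solutions with the same initial point, so only the momenta $(z_{k+1}-z_{k-1})/2$ and $(a_{k+1}-a_{k-1})/2$ contribute. Up to $O(\lambda^{-n})$, these are $C(v'-v)/2$ and $-Cv/2$. The difference of actions is therefore $\frac14v'\cdot Cv'-\frac12v\cdot Cv'+O(\lambda^{-3n/2})$.

To the same accuracy, the action of $a$ on $[0,k]$ is $S(Z)-\frac14v\cdot Cv$. Adding the symmetric contribution of $[k,n]$ leaves $S(Z)+S(Z')-v\cdot Cv'$, as claimed. The argument holds for small complex $Z,Z'$, so Cauchy's estimate controls the derivatives. ∎

A *link* is an orbit from the rest state $0$ to a rest state $r_n=2\pi(k+mn)$. We call $m$ its *gain*, and call the link a *loop* if $m=0$. Choose times $0$ and $L$ outside which the orbit is close to these rest states. The link is then a critical point, in $\xi=(z_0,\dots,z_L)$, of
$$
\Phi(\xi)=S(z_0)+\sum_{j=0}^{L-1}\mathcal L(z_j,z_{j+1})+S(z_L-r_L)-2\pi m\cdot z_L .
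$$
Put $\phi^-=\phi(z_0)$ and $\phi^+=\phi(z_L-r_L)$. A link is *nondegenerate* if $D^2\Phi$ is invertible. It then persists analytically in $(K,b)$ and has the $2\times2$ transfer matrix
$$
g=D\phi^-\,(D^2\Phi)^{-1}(D\phi^+)^{\mathsf T}.
$$

The Hessian is block tridiagonal, with off-diagonal blocks $-1$. A vector annihilated by all block rows but the last therefore vanishes if its first entry does, and the same holds in reverse order. It follows that $g$ is invertible, and that nonzero kernel vectors have nonzero first and last entries.

Join two links across a gap of $n$ steps, translating the second by a rest state. Gains add, and the terms linear in $m$ telescope. By Lemma 1 the joined function is
$$
\Phi_1+\Phi_2-\phi_1^+\cdot\Lambda^{-n}\phi_2^-+O(\lambda^{-3n/2}).\tag{2}
$$
If both links are nondegenerate, so is the joined link for large $n$. Inverting the Hessian of (2) to first order gives
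$$
g=g_1\Lambda^{-n}g_2+O(\lambda^{-3n/2}).\tag{3}
$$
If only the first is nondegenerate, with $\phi_1^+=\kappa$, we can eliminate its variables. Up to a constant, this leaves
$$
\Phi_2-\kappa\cdot\Lambda^{-n}\phi_2^-+O(\lambda^{-3n/2}),\tag{4}
$$
where the remainder depends only on $\phi^-_2$.

All of this applies to a single standard map, where Lemma 1 also holds for slightly complex $K$. At a degenerate scalar link, the Hessian with $z_0$ held fixed is invertible. Indeed, a null vector of that restriction has full image supported at time $0$. Pairing with the kernel vector shows that this image is zero, and hence so is the null vector. At a locally minimizing link, scalar or not, the restricted Hessian is positive definite.

In these cases we can eliminate all variables but $X=\phi^-$, or all but $\phi^+$. In the scalar case, the derivative of the reduced function is a jump of momentum, so it serves as the distance $f(X,K)$.

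We need three facts about the standard map. Much stronger results on its tangencies are due to Duarte [11], but short proofs suffice here.

**Lemma 2.**

*(a) For every $K>0$ there is a nonconstant loop $\chi$ for which $H=-\Delta+K\cos\chi$ is positive definite on $\ell^2(\mathbb Z)$.*

*(b) Fold parameters accumulate at $0$.*

*(c) At a fold parameter there is a nondegenerate loop with $\gamma:=\lambda^Lg<-1$.*

*Proof.* (a) Take an action-minimizing orbit from $0$ to $2\pi$ [12]. Its reduced function is analytic. It is not constant, because a planar map that extends to an automorphism of $\mathbb C^2$ has no saddle connection (Ushiki's theorem [13]).

Join two copies. Reduce the first to $Y=\phi^+$ and the second to $X=\phi^-$. By (2), the joined function is
$$
\Phi_1(Y)+\Phi_2(X)-\lambda^{-n}YX+O(\lambda^{-3n/2}).
$$
It has a local minimum tending to the unperturbed one, where $X,Y\neq0$. At this minimum $|\Phi_i'|\asymp\lambda^{-n}$. Near an isolated minimum of an analytic function, $\Phi_i''/|\Phi_i'|\to+\infty$. So the Hessian is positive definite for large $n$.

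(b) Parametrize the unstable curve by $x_j=\Gamma(\lambda^js)$, where $\Gamma(s)=s+O(s^3)$ is analytic in $(s,K)$. Let
$$
P(s,K)=\tfrac12\big[\Gamma(\lambda s)-\Gamma(s/\lambda)\big]
$$
be the symmetric momentum. As $K\to0$, $\Gamma$ tends in $C^1[0,5]$ to the pendulum separatrix $4\arctan(s/4)$ [14].

Fix any small $K_1$. For $K\le K_1$, $\Gamma$ increases on $[0,5]$ and equals $\pi$ at a point $s_*(K)$, which is continuous and tends to $4$. The orbit through $s_*$ satisfies $x_{-j}=2\pi-x_j$ and is increasing. Thus $P>0$ on the curves $s=\lambda^js_*(K)$. These curves cut the region $s>0$, $0<K\le K_1$ into strips, and in each strip $P>0$ once $K$ is small enough.

Joining $\chi$ and $-\chi$ in a suitable order gives an orbit on the branch $s>0$ with momenta of both signs. Hence $P<0$ somewhere at $K=K_1$. In that strip, take a point of the closure of $\{P<0\}$ with least $K$. It is an interior point with $P=P_s=0$.

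By time reversal, the stable curve is the mirror image of the unstable curve under $P\to-P$. So this point is a degenerate loop, and $f$ is a nonvanishing multiple of $P$. Up to sign, there are arbitrarily small boxes around it such that $f$ is positive on the two sides of constant $X$, nonnegative on the bottom, and negative somewhere inside.

Attach $\chi$ or $-\chi$ on the left, with the sign chosen so that (4) changes $f$ into $f+\epsilon_n$ with $\epsilon_n>0$. We have $\epsilon_n\asymp\lambda^{-n}$. Cauchy's estimate on discs of radius $1/n$ gives $\nabla\epsilon_n=O(n\lambda^{-n})$. On a small box, Łojasiewicz's inequality [15] gives $|\nabla f|\ge|f|^\vartheta$ for some $\vartheta<1$.

For large $n$, the gradient of $f+\epsilon_n$ is therefore nonzero at its zeros. This function is positive on the sides and bottom, and negative somewhere inside. A zero with least $K$ is a fold, with $K<K_1$.

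(c) At a fold, $f\sim a(X-X_0)^{2j}$ for some $a\ne0$ and $j\geq1$. Attach $\pm\chi$ on the left, with the sign that creates two zeros of the new function $\tilde f$. They lie at distance $\asymp\lambda^{-n/2j}$ from $X_0$. At these zeros $\tilde f_X$ has opposite signs and tends to $0$.

Fixing $X$ decouples the two ends of the joined link, so
$$
g=\frac{(d\phi^-/dX)\,(d\phi^+/dX)}{\tilde f_X}.
$$
By (2), $d\phi^-/dX\sim g_\chi\lambda^{-n}$. The factor $d\phi^+/dX$ has a nonzero limit, because the kernel vector has a nonzero last entry. Hence $\lambda^Lg\to-\infty$ on one of the two loops. ∎

Now we turn to Arnold diffusion. The next lemma replaces the computation of an exponentially small Melnikov function.

**Lemma 3.** *Let $K>0$, and let $s_n$ be a nonzero, exponentially decaying sequence. Only countably many real solutions of $\Delta y=K\sin y$ make $\sum_ns_n\sin y_{n+k}$ independent of $k$.*

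*Proof.* Write $(\zeta-1)\sum s_n\zeta^n=\Pi(\zeta)r(\zeta)$. Here $\Pi$ is a polynomial with roots on the unit circle, and $r$ is analytic and nonzero near that circle. If $\tau$ is the shift, $r(\tau)$ is invertible on $\ell^\infty$. Every such solution therefore satisfies the fixed linear recurrence $\Pi(\tau)\Delta y=0$.

The complex solutions of this recurrence are parametrized linearly by $\mathbf y=(y_1,\dots,y_d)\in\mathbb C^d$. The equations $\Delta y_n=K\sin y_n$, $1\le n\le d$, define an analytic subset $\Sigma\subset\mathbb C^d$. On $\Sigma$ we have $|\sin y_n|=O(|\mathbf y|)$, so $|\operatorname{Im}\mathbf y|=O(\log(2+|\mathbf y|))$.

Thus the pluriharmonic function
$$
\operatorname{Re}\sum y_n^2=|\mathbf y|^2-2|\operatorname{Im}\mathbf y|^2
$$
tends to $+\infty$ at infinity on $\Sigma$. It attains a minimum on each irreducible component, and so is constant there. Each component is then compact, hence a point. ∎

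**Lemma 4.** *Fix $K>0$. For all small $b>0$ there is a nonempty compact set $\mathcal C$ of links of gain $(0,1)$, with a neighborhood on which $\Phi$ attains its minimum exactly on $\mathcal C$.*

*Proof.* We use Mather's method of changing the cohomology class [16], in the stepwise form due to Bernard [17].

*Constraints.* The operator $H$ of Lemma 2(a) has nonpositive off-diagonal entries. So $H^{-1}$ has nonnegative, exponentially decaying entries. The sequence $\psi=H^{-1}\mathbf 1$ lies between two positive constants and tends to $1/K$ at both ends.

A *block* is a stretch of $2R$ steps in which a reference sequence $\bar x$ follows $\chi$ or $-\chi$, modulo $2\pi$, for $|n|<R$. Outside blocks, $\bar x$ is at rest in $2\pi\mathbb Z$. We impose $|x-\bar x|\le\delta$. Let $\bar\psi$ equal $\psi$ in blocks and $1/K$ elsewhere. For large $R$,
$$
(-\Delta+K\cos\bar x)\bar\psi\ge\tfrac12 .
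$$

Suppose the action of a bi-infinite sequence cannot be lowered by changing a single $x_n$ within the constraint. Put $t=\sup|x_n-\bar x_n|/\bar\psi_n$. Moving $x_n$ toward $\bar x_n$ is always allowed. At sites approaching the supremum, this gives
$$
t/2\le O(\delta t+b+\lambda^{-R}).
$$
Fix $\delta$ small and then $R$ large. For small $b$ we get $|x-\bar x|\le\delta/2$, so the constraint is inactive. With a single block, the same estimate with $\pm\chi$ in place of $\bar x$ gives
$$
x=\pm\chi+O(b).\tag{5}
$$

*Costs.* Let $Q=[-\delta,\delta]\times\mathbb R/2\pi\mathbb Z$ and $c\in[0,2\pi]$. Give each step the cost $\mathcal L(z,z')-c(y'-y)+\alpha$. Let $A(z,z')$ be its minimum over lifts of $y'$. Write $\star$ for adding costs and minimizing over the intermediate point of $Q$.

We use the following standard facts [18]. There is a unique $\alpha$ for which the powers $A^{\star n}$ are bounded. They are uniformly Lipschitz. The barrier $h=\liminf A^{\star n}$ satisfies $h\star A=A\star h=h$, and it is uniformly approximated by functions $\min_{n_1\le n\le n_2}A^{\star n}$ with $n_1$ large.

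Let $B^\pm_\theta$ be the least cost of a block of the given sign with $y=\theta$ at its center. Put $B^\pm=\min_\theta B^\pm_\theta$.

*Claim.* For small $b$, every $c\in[0,2\pi]$ and every continuous $U$ on $Q$ admit a sign and an angle $\theta$ such that
$$
U\star h\star B^\pm_\theta\star h>U\star h\star B^\pm\star h\quad\text{on all of }Q.\tag{6}
$$

Suppose this fails along a sequence $b\to0$, and put $u=U\star h$. After passing to a subsequence, $c$, $\alpha$ and $u-u(0,0)$ converge. Let $\bar u(y)$ be the limit of the last function on $x=0$. Let $\ell(y,y')$ be the limiting cost of a step with $x=x'=0$. Since $u=u\star A$,
$$
\bar u(y')\le\bar u(y)+\ell(y,y').
$$
Call a sequence *calibrated* if equality holds at each of its steps.

Fix a sign and $\theta$. There is equality in (6) at some endpoint $z_*$. Extend a minimizing block backward using $u=u\star A$, and forward using $h=A\star h$. This gives a bi-infinite sequence with $y_0=\theta$. For every $j\ge R$, it minimizes
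$$
u(z_{-j})+\text{cost}_{[-j,j]}+h(z_j,z_*)
$$
among paths with one block of this sign, wherever the block is placed.

Compare it with the path that has the same $y$ and $x'_n=x_n\pm(\chi_{n-k}-\chi_n)$. By (5), this path is admissible, with its block moved to time $k$. The two translates of $\chi$ are critical and have equal action. Their difference is summable. Letting $j\to\infty$, the excess cost is therefore
$$
0\le b\,\big[J_\pm(\tau^ky)-J_\pm(y)\big]+O_k(b^2),\tag{7}
$$
where
$$
J_\pm(y)=\sum_n\big[\cos y_n-\cos(y_n\pm\chi_n)\big].
$$

The increments of $y$ are uniformly bounded, so we can take a pointwise limit as $b\to0$. By (7), the limit satisfies $J_\pm(y)\le J_\pm(\tau^ky)$ for all $k$.

The limit is also calibrated. Indeed, the excess in (7) is $O_k(b)$. Hence each step of the comparison path before time $k-R$ realizes $u=u\star A$ up to $O_k(b)$. Let first $b\to0$ and then $k\to\infty$.

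Calibrated sequences solve $\Delta y=K\sin y$. Two of them with the same $y_0$ coincide, because the past of one followed by the future of the other is again calibrated, and hence a solution. So each $\theta$ has exactly one calibrated sequence $y^\theta$, and it is the limit for both signs.

This family is invariant under $\tau$. The inequalities $J_\pm\le J_\pm\circ\tau^k$ therefore hold in both directions and are equalities. But
$$
J_+(y)-J_-(y)=2\sum_n\sin\chi_n\sin y_n .
$$
The uncountable family $y^\theta$ contradicts Lemma 3. This proves the claim.

*The chain.* A *stage* consists of a wait of between $n_1$ and $n_2$ steps, a block, and another such wait. Use the value $c$ before the center of the block and $c'$ after it. Lift the central value $y_0$ to $[\theta,\theta+2\pi]$, and add $(c-c')y_0$ to the cost. With this term, $c$ and $c'$ do not change the Euler–Lagrange equation.

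Choose the sign, $\theta$, $n_1$ and $n_2$ from (6). When $c'=c$, for any endpoint, a path with $y_0\in\{\theta,\theta+2\pi\}$ costs a definite amount more than the optimum. This remains true under small changes of $c$, $c'$ and the initial cost $U$, keeping the other data, including $\alpha$, fixed.

The costs $U$ that occur are uniformly Lipschitz, so modulo constants they range over a compact set. A finite cover gives a uniform admissible size for $c'-c$. Hence finitely many successive stages take $c$ from $0$ to $2\pi$, each chosen according to the cost accumulated before it.

Before the first stage, allow infinitely many steps in $Q$ with cost $\mathcal L\ge0$. After the last, allow infinitely many with cost $\mathcal L-2\pi(y'-y)+2\pi^2\ge0$. The total cost has minimizers, by compactness. They avoid all the constraints, so they are orbits.

Finite cost forces their two tails to tend to rest states with momenta $(0,0)$ and $(0,2\pi)$. This convergence is uniform over minimizers. A tail comes $\varepsilon$-close to rest within time $O(\varepsilon^{-2})$, and by minimality its remaining cost is then $O(\varepsilon^2)$.

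Fix one minimizer, and keep all those with the same waiting times, lifts and limits. They form a compact set $\mathcal C$, near which the total cost is $\Phi$ plus a constant. ∎

These links may be degenerate. The next step removes this defect without perturbing the map. It is a four-dimensional counterpart of the passage from topological to transverse crossings for analytic planar maps [19], and its area estimate is in the spirit of Yomdin's [20].

**Lemma 5.** *Fix $K>0$. For all small $b>0$ there is a nondegenerate link of gain $(0,1)$.*

*Proof.* A link in $\mathcal C$ is determined by $X=\phi^-\in\mathbb R^2$. Eliminating the other variables gives a function $\Phi(X)$, analytic near a finite union $\mathcal N$ of closed discs. Its minimum on $\mathcal N$ is attained only in the interior.

Attach on the left a nondegenerate loop with $\phi^+=(\kappa_w,\kappa_s)$ and $\kappa_w>0$. For large $n$, the function (4) has an interior minimizer $X_n$. Suppose it is degenerate for infinitely many $n$. Then the least singular value $s_{\min}$ of $D^2\Phi(X_n)$ is $O(\lambda^{-3n/2})$, and
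$$
\nabla\Phi(X_n)=(t_n,a_nt_n^\sigma),\qquad t_n\asymp\lambda^{-n},\qquad a_n\to a=\kappa_s/\kappa_w^\sigma .
$$
So these gradients eventually lie in the compact subanalytic set
$$
\mathcal Y=\nabla\Phi\big(\{X\in\mathcal N:\ s_{\min}(D^2\Phi)\le|\nabla\Phi|^{4/3}\}\big),
$$
which does not depend on the loop.

Near the origin, the boundary of $\mathcal Y$ in $t>0$ consists of finitely many Puiseux arcs $(t,v_i(t))$ [15]. Each ratio $v_i(t)/t^\sigma$ has a limit in $[-\infty,\infty]$. If $a$ differs from these limits, $\mathcal Y$ contains a whole sector
$$
\{(t,a't^\sigma):\ |a'-a|<d,\ 0<t<t_0\}.
$$
Its area inside the disc of radius $r$ is then at least a constant times $r^{1+\sigma}$.

On the other hand, the area formula bounds this area by
$$
r^{4/3}\int_{\{|\nabla\Phi|\le r\}}\|D^2\Phi\|\,dX=O(r^{7/3}).
$$
The integral is $O(r)$ because each $\partial_j\Phi$ has a uniformly bounded number of intervals of monotonicity on lines parallel to the axes [15]. Since $1+\sigma<7/3$, this is a contradiction. Only finitely many values of $a$ can therefore fail.

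It remains to produce infinitely many values of $a$. For small $b$, both $(\chi,-\chi)$ and the continuation of $(\chi,0)$ are nondegenerate loops. Place the latter before the former, across a gap $k$. As $k\to\infty$, $\phi^+$ tends to a nonzero multiple of $e_w$, which we may take positive.

Moreover $\kappa_s\ne0$. Otherwise the tail would lie in the invariant plane, since $\phi$ is injective and commutes with $(x,y)\to(-y,-x)$. The whole orbit would then lie in that plane modulo $2\pi$, which it does not. Thus $0\ne a\to0$. ∎

So far the drifting orbit is hyperbolic. We now arrange that the dominant entry of its transfer matrix changes sign as $b$ varies. Geometrically, this is an inclination flip.

**Lemma 6.** *Let $K_0$ be a fold parameter. There are arbitrarily small $0<b_-<b_+$ and a link of gain $(0,1)$, nondegenerate near $\{K_0\}\times[b_-,b_+]$, whose entry $g_{ww}$ has opposite signs at $(K_0,b_-)$ and $(K_0,b_+)$.*

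*Proof.* Let $\chi^*$ be the loop of Lemma 2(c). The loops $(\chi^*,0)$ and $(0,\chi^*)$ persist for small $b$. At $b=0$ their matrices, in the basis $e_w,e_s$, are
$$
g^{\pm}=\frac{\lambda^{-L}}2\begin{pmatrix}\gamma+1&\pm(\gamma-1)\\ \pm(\gamma-1)&\gamma+1\end{pmatrix}.
$$
Join them across a gap $n$ to obtain a loop $F$. By (3), uniformly for small $b\ge0$,
$$
\lambda^ng^F_{ww}=g^+_{ww}g^-_{ww}+(\lambda/\mu)^ng^+_{ws}g^-_{sw}+O(\lambda^{-n/2}).
$$
At $b=0$ the right side tends to $\lambda^{-2L}\gamma<0$. At any fixed small $b_1>0$ it tends to $g^+_{ww}g^-_{ww}>0$. Fix a large $n$. Being analytic, $g^F_{ww}$ changes sign at an isolated zero $b_*\in(0,b_1)$.

At $(K_0,b_*)$ take a link $G$ from Lemma 5. We may assume $g^G_{ww}\neq0$. If it vanishes, invertibility gives $g^G_{sw}\ne0$. Attaching the first of the two loops across a large gap $k$ then produces the entry
$$
g^+_{ws}g^G_{sw}\mu^{-k}+O(\lambda^{-3k/2})\neq0 .
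$$

Choose $b_-<b_*<b_+$ so close that $G$ persists with $g^G_{ww}\ne0$, and $g^F_{ww}$ has opposite signs at $b_\pm$. Join $F$ to $G$ across a large gap $k$. By (3), $\lambda^kg_{ww}\to g^F_{ww}g^G_{ww}$. ∎

Next we close the orbit up through the tangency. Elliptic orbits near a tangency of a four-dimensional symplectic map were obtained for a saddle-focus in [21]. Here the multipliers of the saddle are real, and Lemma 6 takes the place of their rotation.

**Lemma 7.** *Let $\Theta$ be a closed square in $\{0<\theta_1<\theta_2<\pi\}$, and let $K_0$ be a fold parameter. For every neighborhood of $(K_0,0)$ there is $N$ with the following property. Each $\theta\in\Theta$ admits parameters in that neighborhood, with $b>0$, and an orbit with $p(n+N)=p(n)+(0,2\pi)$ that is periodic modulo $2\pi$ and has multipliers $e^{\pm i\theta_1},e^{\pm i\theta_2}$.*

*Proof.* Let $t_n$ be the tangent orbit of the standard map. Let $\Phi_0$ and $\phi^\pm$ belong to the loop $(t_n,-t_n)$, which exists at $K_0$ for every $b$. Its Hessian on $\ell^2$ splits as $H_t\oplus(H_t+2b)$, where $H_t=-\Delta+K_0\cos t$. Zero is a simple isolated eigenvalue of $H_t$. For small $b>0$ the kernel is thus one-dimensional and lies in the invariant plane.

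Near this loop, let $\nu_0$ be the small eigenvalue of $D^2\Phi_0$ and $\zeta_0$ its unit eigenvector. Kernel vectors have nonzero end entries, and $\phi$ preserves the line $\mathbb Re_w$. Hence
$$
\varkappa=(\zeta_0\cdot\nabla\phi^+_w)(\zeta_0\cdot\nabla\phi^-_w)\ne0 .
$$

Form an infinite chain in which this loop alternates with the link of Lemma 6, with all gaps equal to $n$. Eliminate the variables of the nondegenerate links. By (2), the remaining action is $\sum_k\Psi(\xi_k,\xi_{k+1})$, where $\Psi(\xi,\xi')=\Phi_0(\xi)+O(\lambda^{-n})$ up to a constant. Its mixed derivative is $-E$, with
$$
E=(D\phi^+)^{\mathsf T}\Lambda^{-n}g\,\Lambda^{-n}D\phi^-+O(\lambda^{-5n/2}).\tag{8}
$$

A constant critical sequence $\xi_k=\xi$ is an orbit of the required kind, with period $N$ equal to the length of one cell of the chain. Its Jacobi equation is
$$
M\,\delta\xi_k=E\,\delta\xi_{k+1}+E^{\mathsf T}\delta\xi_{k-1},
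$$
where $M=D^2\Phi_0+O(\lambda^{-n})$ is symmetric. Therefore $e^{\pm i\vartheta}$ are multipliers whenever the Hermitian matrix
$$
M-e^{i\vartheta}E-e^{-i\vartheta}E^{\mathsf T}
$$
is singular.

This matrix has exactly one small eigenvalue. If $\nu$ and $\zeta$ are the small eigenvalue and unit eigenvector of $M$, it equals
$$
\nu(\vartheta)=\nu-2\cos\vartheta\;\zeta\cdot E\zeta+O(\lambda^{-4n}).
$$
Since $\mu>\lambda$ on $[b_-,b_+]$, equation (8) gives $\lambda^{2n}\zeta\cdot E\zeta\to\varkappa g_{ww}$ uniformly.

We solve, for the unknowns $(\xi,K,b)$, the system
$$
(\partial_1+\partial_2)\Psi(\xi,\xi)=0,\qquad \nu(\theta_1)=0,\qquad \lambda^{2n}\frac{\nu(\theta_1)-\nu(\theta_2)}{2(\cos\theta_2-\cos\theta_1)}=0 .
$$
As $n\to\infty$ it converges, uniformly in the unknowns and in $\theta\in\Theta$, to
$$
\nabla\Phi_0=0,\qquad \nu_0=0,\qquad \varkappa g_{ww}=0.\tag{9}
$$

For each $b$, the first equation in (9) defines the regular curve $f(X,K)=0$ in the invariant plane. On this curve $K$ is a function of $X$ with a strict extremum at the tangency. Along it, $\nu_0$ is a nonvanishing multiple of $f_X$, and so changes sign exactly once. Thus the first two equations have a unique zero, of degree $\pm1$, in a small ball $\mathcal B$ of the variables $(\xi,K)$. The ball can be chosen independently of $b\in[b_-,b_+]$.

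If $\mathcal B$ is small enough, the third function has opposite strict signs on the faces $b=b_\pm$. Deform it linearly to a multiple of $b-(b_-+b_+)/2$ with the same signs. No zero meets the boundary of $\mathcal B\times[b_-,b_+]$ during the deformation. Hence (9) has Brouwer degree $\pm1$, and the perturbed system has a solution for all large $n$ and all $\theta\in\Theta$. ∎

We can now pass to the diffusion coefficient. Fix $N$ as in Lemma 7. The periodic points with four distinct nonreal multipliers on the unit circle form an analytic surface, which is locally a graph over $(K,b)$. The map $\theta$ from the part of this surface over the chosen neighborhood covers $\Theta$. By Sard's theorem it has a regular point among the accelerator modes just constructed. So there is an open set $\mathcal O$ on which such a mode exists and $(K,b)\mapsto\theta$ is a diffeomorphism onto its image. This proves part 1 of the theorem.

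For part 2 we use the parameters in place of a twist condition, an idea familiar from KAM theory with external parameters [22].

**Lemma 8.** *Let $G_\theta$ be an analytic family of symplectic maps near $0\in\mathbb R^4$, fixing $0$, with distinct nonreal multipliers $e^{\pm i\theta_1},e^{\pm i\theta_2}$. Fix a small ball about $0$. For almost every $\theta$, a set of positive volume stays in this ball forever.*

*Proof.* We use the classical KAM theorem in the following form [23]. Suppose an elliptic fixed point of an analytic symplectic map is nonresonant and has a nondegenerate Birkhoff twist matrix. Then, for any given neighborhood, the points that stay in it forever have density one at the fixed point.

Fix a nonresonant $\theta_*$, changing the signs of the angles if the normal form requires it. For $\theta$ near $\theta_*$, choose coordinates $w=(q,p)$, analytic in $\theta$, in which $G_\theta$ agrees up to $O(|w|^4)$ with the time-one flow of
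$$
\mathcal H(I,\theta)=\theta\cdot I+\tfrac12I\cdot W(\theta)I .
$$
On the space of $(w,\theta)$, write
$$
G_\theta^*(p\,dq)-p\,dq=d\mathcal S+a\cdot d\theta,\qquad \mathcal S(0,\theta)=0 .
$$
Then $a=\partial_\theta\mathcal H+O(|w|^5)$.

Add two oscillators with actions $\rho_j\ge0$ and angles $\varphi_j$, and put $\theta=\theta_*+\rho$. The map
$$
(w,\rho,\varphi)\mapsto(G_{\theta_*+\rho}w,\ \rho,\ \varphi+\omega+a)
$$
is symplectic, and it is analytic in Cartesian coordinates near $0\in\mathbb R^8$. Choose the constant vector $\omega$ so that this fixed point is nonresonant. Its twist matrix is
$$
\begin{pmatrix}W(\theta_*)&1\\1&0\end{pmatrix},
$$
which is always nondegenerate.

By the KAM theorem and Fubini's theorem, the parameters for which the conclusion fails have vanishing relative measure in $\theta_*+[0,\varepsilon]^2$ as $\varepsilon\to0$. This holds at almost every $\theta_*$. By Lebesgue's density theorem, those parameters form a null set. ∎

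Apply Lemma 8 to the $N$th iterate of (1), reduced modulo $2\pi$ and centered at the mode. Each trapped orbit gains $(0,2\pi)$ in momentum every $N$ steps, up to a bounded total error. Exchanging the two elements gives a second set of positive volume, which accelerates along $p_1$. Together these give the lower bound in every direction $e$, and part 2 follows.

For the last assertion, take $K_0$ so small that invariant circles confine all homoclinic orbits of the standard map to $|p|<\eta/2$. The first component of our mode follows a concatenation of such orbits. The error is made arbitrarily small by taking $\delta$, $b$ and $|K-K_0|$ small and the gaps large. Hence $|p_1|<\eta$ on the mode and on the orbits trapped near it. This completes the proof of the theorem.

Accelerator modes are a familiar cause of anomalous transport in standard maps above the threshold of global chaos [2,24], and they have also been studied in four dimensions [25]. The modes found here occur where the uncoupled maps allow no global transport at all. They show that no finite formula or upper bound for $D$ can hold for almost all parameters near the integrable limit. This includes a power law in $b$, as fitted in [3].

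The result does not contradict the finite-time measurements of [3]. Near the integrable limit, Nekhoroshev's theorem for maps [9] forces $N$ to be exponentially large. We give no lower bound on the size of $\mathcal O$ or on the trapped volume. Nor do we decide whether the particular values of $K$ used in [3] are limits of fold parameters.

In summary, Arnold diffusion in the Froeschlé map can be linearly stable and can carry positive volume. This happens for a set of parameters of positive measure in every neighborhood of the integrable limit. For these parameters, motion along a single resonance makes the global diffusion coefficient infinite. It remains open whether such parameters accumulate at $(K,0)$ for every $K>0$, and whether the same cancellation of instabilities is possible for three or more coupled maps.
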